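\documentclass[10pt]{amsart}
\usepackage{bm,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}[1]{\langle #1 \rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\title[Asymptotics for the Ostrovsky--Hunter equation]{Large time asymptotics of entropy solutions\\ to the Ostrovsky--Hunter equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the large time behavior of the Ostrovsky--Hunter equation for bounded, compactly supported data of mean zero and of arbitrary size.
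By means of a second order version of Oleinik's inequality, we show that the shocks stay in a fixed interval and decay, and that every such entropy solution exhibits modified scattering.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem for the Ostrovsky--Hunter equation
\begin{equation} \label{OH}
\begin{aligned}
& (u_t+uu_x)_x = u, \\
& u(0,x)=u_0(x),
\end{aligned}
\end{equation}
where $u:\R_+\times\R\to\R$.
It is also called the reduced Ostrovsky or the Vakhnenko equation, and it models long waves in a rotating fluid (see \cite{Hun90}).
Up to multiplying $u$ by a constant, it is the case $q=2$ of the family
\begin{equation} \label{gOH}
u_{tx}=u+(u^q)_{xx} .
\end{equation}

Let us recall what is known for large time.
For $q\ge4$, small localized solutions to \eqref{gOH} scatter (Stefanov et al. \cite{SSK10}, Hayashi et al. \cite{HNN13}).
For the short-pulse equation $q=3$, modified scattering of small solutions was proved by Niizato \cite{Nii14}, Hayashi and Naumkin \cite{HN15}, and Okamoto \cite{Oka17}.
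All these results concern classical solutions, and some restriction on the data is then unavoidable, because large waves break \cite{Hun90, Boy05, LPS10}.
For $q=2$, Grimshaw et al. \cite{GHJ12} conjectured that breaking is decided by the sign of $1-3u_0''$, and Grimshaw and Pelinovsky \cite{GP14} proved global existence in $H^3(\R)$ when $1-3u_0''>0$.
Under the same sign condition, Boutet de Monvel and Shepelsky \cite{BS15} obtained the asymptotics of smooth, rapidly decaying solutions from a Riemann--Hilbert problem (see also \cite{MF23, HWZ24}).
If $1-3u_0''$ is negative anywhere, then the classical solution breaks down (see Appendix \ref{appendix}), and one has to pass to entropy solutions.
Their well-posedness and Oleinik's inequality were studied by Coclite and di Ruvo \cite{CdR15}.
To our knowledge, their large time behavior has not been determined.
Shocks destroy both the regularity needed in the small data theory and the isospectrality needed for inverse scattering.

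Here we prove modified scattering with no assumption on the size, the regularity, or the curvature of the data.

Write $p:=\partial_x^{-1}u$, which belongs to $H^1(\R)$ if $u\in L^2(\R)\cap\dot H^{-1}(\R)$.
An \emph{entropy solution} to \eqref{OH} is a function
\[
u\in L^\infty_{\rm loc}([0,\infty);L^2\cap L^\infty\cap\dot H^{-1})\cap C([0,\infty);L^1_{\rm loc})
\]
with $u(0)=u_0$ that satisfies $u_t+(u^2/2)_x=p$ in the sense of Kruzhkov \cite{Kru70}.

\begin{thm} \label{thm}
Let $u_0\in L^\infty(\R)$ have compact support and $\int_\R u_0\,dx=0$.
Then \eqref{OH} has a unique global entropy solution $u$, and the following hold.

{\rm (i)} There is $R_0>0$ such that, for all $t\ge0$, the function $u(t,\cdot)$ vanishes on $[R_0,\infty)$ and is smooth on $(-\infty,-R_0]$.
For $t\ge1$ and $R\ge R_0$,
\[
\int_{-R}^\infty u(t,x)^2dx\lesssim R^3t^{-2}, \qquad
\sup_{x\in\R}|u(t,x-)-u(t,x+)|\lesssim t^{-\frac65}.
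\]

{\rm (ii)} There is a unique continuous function $W:\R_-\to\C$ with
\begin{equation} \label{H2}
\int_{\R_-}(1+v^{-2})|W(v)|^2dv<\infty
\end{equation}
such that the function
\[
u_{\rm as}(t,x):=\frac{2}{\sqrt t}\bm1_{\R_-}(x)\Re\bigg\{W\Big(\frac xt\Big)\exp\bigg(-2i\sqrt{t|x|}-\frac{2i}{3}\Big(\frac{t}{|x|}\Big)^{\frac32}\Big|W\Big(\frac xt\Big)\Big|^2\log t\bigg)\bigg\}
\]
satisfies
\begin{equation} \label{L2}
\lim_{t\to\infty}\|u(t)-u_{\rm as}(t)\|_{L^2(\R)}=0
\end{equation}
and, for every compact set $K\subset\R_-$ and every $0<\kappa<\frac1{10}$,
\begin{equation} \label{pointwise}
u(t,x)=u_{\rm as}(t,x)+O\big(t^{-\frac12-\kappa}\big) \quad\text{uniformly for } x/t\in K .
\end{equation}
Moreover, $\|u(t)\|_{L^\infty(\R)}\to0$ as $t\to\infty$.
\end{thm}

The condition of mean zero is the usual constraint $u_0\in\dot H^{-1}(\R)$.
For the Burgers equation, solutions with such data approach an N-wave bounded by two shocks \cite{Lax57}, and all the energy is dissipated.
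For \eqref{OH}, the energy that is not dissipated escapes from the shocks as a smooth wave train.
We have $W\ne0$, for example, whenever $\int_\R xu_0\,dx\ne0$.
The ray $x=vt$ carries the frequency $|v|^{-\frac12}$, so \eqref{H2} says that the final state lies in $H^2(\R)$, although $u_0$ is only bounded.

We point out two limitations.
The rate $t^{-\frac12}$ is proved locally uniformly in the velocity, and we obtain no rate for $\|u(t)\|_{L^\infty(\R)}$.
Also, the compact support is used in an essential way.

The main new tool is the following.
The slope $u_x$ solves the Riccati equation $V_t+uV_x+V^2=u$.
We observe that a second solution $V\ge u_x$ of the same equation can be chosen so that $V_x\le\frac13$ for all time, also across shocks.
The two nonnegative quantities $D=V-u_x$ and $n=1-3V_x$ then satisfy
\begin{equation} \label{intro:e}
\partial_t\frac{D^2}{n}+\partial_x\Big(u\frac{D^2}{n}\Big)\le-2\frac{D^3}{n^2}.
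\end{equation}
This forces $D$ to decay, so that every entropy solution approaches the class $u_{xx}\le\frac13$.
In this class the identity $\int u^3dx=\int p^2u_{xx}dx$ shows that the dispersive flux of energy dominates the nonlinear one, whatever the amplitude.
This leads to local energy decay and to a characteristic that never enters a shock.

To the left of this characteristic we use integrability.
There \eqref{OH} becomes the Tzitz\'eica equation \cite{KLM14, GP14}.
As in Vakhnenko and Parkes \cite{VP02}, we take the time as the variable of the spectral problem.
Its potential is the trace of $u$ on the characteristic, which records the whole effect of the shocks.
We then apply the method of Deift and Zhou \cite{DZ93}.

In \S\ref{S:energy}, we construct the solution and prove \eqref{intro:e}.
Local decay is shown in \S\ref{S:local}, and the characteristics are studied in \S\ref{S:char}.
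We define the scattering data in \S\ref{S:scat} and carry out the steepest descent in \S\ref{S:sd}.
The proof of Theorem \ref{thm} is completed in \S\ref{S:proof}.
Appendix \ref{appendix} contains a short proof of the breaking half of the conjecture in \cite{GHJ12}.

We close this section with some notation.
We fix $\ell>0$ with $\supp u_0\subset[-\ell,\ell]$, and set $\R_-:=(-\infty,0)$ and $\lr\lambda:=(1+|\lambda|^2)^{\frac12}$.
Both $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CY$, where $C$ may depend on $u_0$.
A subscript indicates further dependence.
For an interval $I$, we denote by $cI$ the concentric interval of length $c|I|$.

\section{Energy estimates and one-sided bounds} \label{S:energy}

Since $2up=(p^2)_x$, every entropy solution satisfies
\begin{equation} \label{energy}
\partial_t(u^2)+\partial_x\Big(\frac23u^3-p^2\Big)\le0 .
\end{equation}

\begin{lem} \label{lem:barrier}
Let $u$ be an entropy solution and let $s\in C^1([t_1,t_2])$ be nondecreasing.
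Assume that $u(t_1,x)=0$ for $x>s(t_1)$, and that $u(t,x)\le\dot s(t)$ for $x>s(t)$.
Then $u(t,x)=0$ for $x>s(t)$ and $t_1\le t\le t_2$.
\end{lem}

\begin{proof}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $\R_-$, $\chi>0$ on $(0,\infty)$, and $\chi=1$ on $[1,\infty)$.
By \eqref{energy},
\[
\frac d{dt}\int\chi(x-s)u^2dx\le\int\chi'(x-s)\Big(\frac23u^3-\dot su^2-p^2\Big)dx\le0. \qedhere
\]
\end{proof}

The next lemma is standard (cf. \cite{CdR15}), but we need bounds that are uniform in time.
For $0<\eps<1$, let $u^\eps$ solve
\begin{equation} \label{visc}
u_t+uu_x=p+\eps u_{xx}, \qquad p=\partial_x^{-1}u,
\end{equation}
with data obtained by mollifying $u_0$ at scale $\eps$.
The group $e^{t\partial_x^{-1}}$ is unitary on every $H^k(\R)$.
Hence the usual argument for the viscous Burgers equation gives a global solution with $p^\eps\in C([0,\infty);H^k(\R))$ for all $k$, and
\begin{equation} \label{dissip}
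\|u^\eps(t)\|_{L^2}^2+2\eps\int_0^t\|u^\eps_x\|_{L^2}^2dt'\le\|u_0\|_{L^2}^2 .
\end{equation}

\begin{lem} \label{lem:wp}
Uniformly in $\eps$ and $t>0$,
\begin{equation} \label{unif}
\|u^\eps(t)\|_{L^\infty}+\|p^\eps(t)\|_{H^1}\le C, \qquad u^\eps_x\le t^{-1}+C .
\end{equation}
Problem \eqref{OH} has a unique entropy solution $u$.
For each $t>0$, $u^\eps(t)\to u(t)$ in $L^1_{\rm loc}$ and $p^\eps(t)\to p(t)$ locally uniformly.
\end{lem}

\begin{proof}
We drop $\eps$.
Duhamel's formula and the maximum principle give
\[
\|p(t)\|_{L^2}\le\|p(0)\|_{L^2}+\int_0^t\|u\|_{L^2}\|u\|_{L^\infty}dt', \quad
\|u(t)\|_{L^\infty}\le\|u_0\|_{L^\infty}+\int_0^t\|p\|_{H^1}dt' .
\]
By \eqref{dissip} and Gronwall's inequality, $u$ is bounded for $t\le1$.
Let $M$ be the supremum of $|u|$ on $[0,T]\times\R$.
The function $w=u_x$ satisfies
\begin{equation} \label{riccati}
w_t+uw_x+w^2=u+\eps w_{xx},
\end{equation}
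so that $w\le t^{-1}+M^{\frac12}$.
From $\|u\|_{L^\infty}^3\le3\|u\|_{L^2}^2\sup w$ we get $M^3\lesssim1+M^{\frac12}$, that is, $M\lesssim1$.
The bound for $p$ now follows from \eqref{dissip} and
\[
\frac d{dt}\int\Big(p^2+\frac13u^3\Big)dx=-2\eps\int(u^2+uu_x^2)dx .
\]
By \eqref{unif}, the family $u^\eps$ is compact in $C((0,\infty);L^1_{\rm loc})$, and its limits satisfy Kruzhkov's inequalities.
They attain $u_0$ weakly in $L^2$, and hence strongly by \eqref{dissip}.

Let $u$ and $\wt u$ be entropy solutions.
By Lemma \ref{lem:barrier}, they vanish for large $x$ on bounded time intervals.
Thus $p=-\int_x^\infty u\,dy$, and $\int e^x|p-\wt p|dx\le\int e^x|u-\wt u|dx$.
Kruzhkov's inequality yields $\frac d{dt}\int e^x|u-\wt u|dx\le C\int e^x|u-\wt u|dx$, which proves uniqueness.
\end{proof}

The following proposition is the basis of the paper.

\begin{prop} \label{prop:V}
Let $u=u^\eps$.
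There are a constant $A\ge1$, independent of $\eps$, and a function $V$ on $[1,\infty)\times\R$ such that
\[
D:=V-u_x\ge0, \qquad n:=1-3V_x>0, \qquad |V|\le A, \qquad \beta:=D/n\le A,
\]
and
\begin{equation} \label{lyap}
\partial_t(\beta^2n)+\partial_x(u\beta^2n)\le-2\beta^3n+\eps\partial_x^2(\beta^2n).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{unif}, there is $A_0\ge1$ with $u_x(\frac12,\cdot)\le A_0$ and $|u|\le A_0$.
Let $V$ be the solution to \eqref{riccati} with $V(\frac12,\cdot)=A_0$.
By comparison, $u_x\le V\le A_0$, so that $V$ is global.
Set $Lf:=f_t+(uf)_x-\eps f_{xx}$.
Subtracting the equations for $V$ and $u_x$ gives the first of the identities
\begin{equation} \label{Dn}
LD=-VD, \qquad Ln=2D-2Vn .
\end{equation}
The second one follows from $L1=u_x$ and $LV_x=u_x-2VV_x$.
Since $D\ge0$ and $n=1$ initially, the maximum principle gives a positive lower bound for $n$ on bounded time intervals (depending on $\eps$).
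Hence
\[
-2A_0\le u(x+1)-u(x)\le\int_x^{x+1}Vdy\le V(x)+\tfrac16 .
\]
The function $b(t):=(2t-1)^{-1}+A_0/2$ satisfies $b'+2b^2\ge A_0b$.
Therefore
\[
(L+V+2b)(D-bn)=(Vb-2b^2-b')n\le0,
\]
and $\beta\le b$.
Finally, \eqref{Dn} yields
\[
L(D^2/n)=2\beta LD-\beta^2Ln-2\eps n\beta_x^2=-2\beta^3n-2\eps n\beta_x^2. \qedhere
\]
\end{proof}

We enlarge $A$ so that $|u^\eps|\le A$ for all $t$, and $u_x^\eps\le A$ for $t\ge1$.

\section{Local decay estimates} \label{S:local}

\begin{prop} \label{prop:local}
There is $R_1>0$ such that $u(t,x)=0$ for $x\ge R_1$ and all $t\ge0$.
For $t\ge1$, $R\ge R_1$, and $x,x'\ge-R$, we have
\begin{gather}
\int_{-R}^\infty u(t,y)^2dy\lesssim R^3t^{-2}, \qquad |u(t,x)|\lesssim_Rt^{-\frac45}, \label{localdecay}\\
|u(t,x)-u(t,x')|\lesssim_Rt^{-\frac65} \quad\text{if } |x-x'|\le t^{-\frac45}. \label{osc}
\end{gather}
\end{prop}

We need two interpolation inequalities.
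In both of them $u=u^\eps$, and $t\ge1$ is fixed.

\begin{lem} \label{lem:interp}
There is an absolute constant $C_0$ such that, for any interval $I$ of radius $h$,
\[
h\sup_I|V|+\sup_I|u|\le C_0\Big(h^2+\min\big\{h^{-\frac32}\|p\|_{L^2(2I)},h^{-\frac12}\|u\|_{L^2(2I)}\big\}+\int_{2I}D\,dx\Big).
\]
Moreover, $\int_In\,dx\le|I|+6\sup_I|V|$.
\end{lem}

\begin{proof}
Let $\varphi\ge0$ be a bump function at scale $h$ with integral one, supported in the right component of $2I\setminus I$.
Since $V_x\le\frac13$, we have on $I$
\[
V+h\ge\int\varphi V\,dx=\int\varphi D\,dx-\int\varphi'u\,dx=\int\varphi D\,dx+\int\varphi''p\,dx .
\]
The left component gives the upper bound for $V$.
For $u$, take $\varphi$ supported in $I$, and use $\int\varphi u\,dx=-\int\varphi'p\,dx$ together with
\begin{equation} \label{oscI}
\osc_Iu\le|I|\sup_I|V|+\int_ID\,dx .
\end{equation}
The last assertion follows from the definition of $n$.
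\end{proof}

\begin{lem} \label{lem:cubic}
If $\chi>0$ and $|\chi'|\le\chi$, then
\[
\int\chi|u|^3(1+n)\,dx\lesssim\int\chi(p^2+\beta^3n)\,dx .
\]
\end{lem}

\begin{proof}
Let $u(x)\ne0$.
Let $I$ be the largest interval centered at $x$ whose radius $h$ satisfies $h\sup_I|V|+\sup_I|u|\ge2C_0h^2$.
Since $u$ and $V$ are bounded, $h\lesssim1$.
By maximality, $|V|\lesssim h$ and $|u|\lesssim h^2$ on $10I$, so that
\[
\int_{10I}n\,dx\lesssim h, \qquad \int_{10I}|u|^3(1+n)\,dx\lesssim h^7 .
\]
On the other hand, Lemma \ref{lem:interp} and H\"older's inequality give
\[
h^2\lesssim h^{-\frac32}\|p\|_{L^2(2I)}+h^{\frac23}\Big(\int_{2I}\beta^3n\,dx\Big)^{\frac13}.
\]
As $h\lesssim1$, this implies $h^7\lesssim\int_{2I}(p^2+\beta^3n)dx$.
By Vitali's lemma, we can select disjoint intervals $2I$ such that the intervals $10I$ cover $\{u\ne0\}$.
The weight $\chi$ is comparable to a constant on each $10I$, and summation completes the proof.
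\end{proof}

We also record an identity that follows from $p_x=u$ by integration by parts:
\begin{equation} \label{cubicid}
\int\chi u^3dx=\int\chi p^2u_{xx}\,dx-\int(3\chi'pu^2+\chi''p^2u)\,dx .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $R$ be large.
We make the bootstrap assumption that the entropy solution satisfies
\begin{equation} \label{boot}
u(t,x)=0 \quad\text{for } x\ge R,\ 0\le t\le T .
\end{equation}
By Lemma \ref{lem:barrier}, it holds for $T=2$.
The constants below do not depend on $R$, $T$, or $\eps$.

\emph{Step 1: a Lyapunov functional.}
Fix a smooth function $\chi_1>0$ that equals $e^x$ for $x\le2$ and $e^{-x}$ for $x\ge3$, and let $\chi(x):=\chi_1(x/R)$.
For $u=u^\eps$ and $t\ge1$, set
\[
E:=\int\chi u^2dx,\quad N:=\int\chi p^2dx,\quad Y:=\int\chi\beta^2n\,dx,\quad Z:=\int\chi\beta^3n\,dx .
\]
Note that $\int\chi n\,dx=\int(\chi+3\chi'V)dx\lesssim R$.
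Inserting $u_{xx}=\frac13(1-n)-D_x$ in \eqref{cubicid}, we obtain
\[
\int\chi u^3dx=\frac N3+\int\Big(-\frac13\chi p^2+2\chi pu\beta+\chi'p^2\beta\Big)n\,dx-\int(3\chi'pu^2+\chi''p^2u)\,dx .
\]
Here $|\chi'|\beta\le\frac16\chi$, and for every $\delta>0$,
\[
2|pu|\beta\le\tfrac16p^2+6A|u|\beta^2\le\tfrac16p^2+\delta|u|^3+C_\delta\beta^3 .
\]
The last integral is $O(R^{-1}\int\chi(p^2+|u|^3)dx)$.
Taking $\delta$ small and $R$ large, we deduce from Lemma \ref{lem:cubic} that
\begin{equation} \label{cubicbound}
\int\chi u^3dx\le\frac12N+CZ .
\end{equation}

Let $o(1)$ denote functions that tend to zero in $L^1(1,T)$ as $\eps\to0$.
We have $\chi'=\chi/R$ for $x\le2R$.
For $x\ge R$, the bounded functions $u^\eps$ and $p^\eps$ tend to zero by \eqref{boot}.
Thus \eqref{visc} and \eqref{cubicbound} give
\[
E'=\frac1R\int\chi\Big(\frac23u^3-p^2\Big)dx-2\eps\int\chi u_x^2\,dx+o(1)\le-\frac{2N}{3R}+\frac{CZ}R+o(1).
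\]
By \eqref{lyap}, Young's inequality, and Lemma \ref{lem:cubic},
\[
Y'\le-2Z+\frac CR\int\chi|u|\beta^2n\,dx+o(1)\le-Z+\frac{CN}{R^3}+o(1).
\]
Hence, for a small constant $c_0>0$ and large $R$, the functional $F:=E+c_0R^2Y$ satisfies
\[
F'\le-c\,(R^{-1}N+R^2Z)+o(1).
\]
H\"older's inequality and Lemma \ref{lem:cubic} yield $E^{\frac32}\lesssim R^{\frac12}(N+Z)$ and $Y^{\frac32}\lesssim R^{\frac12}Z$.
Therefore $F'\le-cR^{-\frac32}F^{\frac32}+o(1)$.
Since $F(1)\lesssim R^3$, we conclude that
\begin{equation} \label{EY}
\limsup_{\eps\to0}\big(E(t)+R^2Y(t)\big)\lesssim R^3t^{-2}, \qquad 1\le t\le T .
\end{equation}

\emph{Step 2: pointwise bounds.}
The following estimates hold for $|x|\le2R$ and $1\le t\le T$, in the limit $\eps\to0$.
For an interval $I$ in $[-3R,3R]$, \eqref{EY} gives
\begin{equation} \label{DI}
\int_ID\,dx\lesssim R^{\frac12}t^{-1}\Big(\int_In\,dx\Big)^{\frac12}.
\end{equation}
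Lemma \ref{lem:interp} with $h=t^{-\frac25}$ therefore shows that
\[
|u|\lesssim R^{\frac32}t^{-\frac45}, \qquad |V|\lesssim\varrho:=\min\{1,R^{\frac32}t^{-\frac25}\}.
\]
If $|I|\le t^{-\frac45}$, then $\int_In\,dx\lesssim\varrho$.
By \eqref{oscI} and \eqref{DI}, the entropy solution satisfies
\begin{equation} \label{osc2}
\osc_Iu(t)\lesssim\varrho|I|+(\varrho R)^{\frac12}t^{-1}.
\end{equation}
This proves \eqref{localdecay} and \eqref{osc} for $t\le T$.

\emph{Step 3: the front.}
Since $\varrho\le R^{\frac12}t^{-\frac2{15}}$, \eqref{osc2} gives $\osc_Iu(t)\le C_1R^{\frac34}t^{-\frac{16}{15}}$ when $|I|\le T^{-2}$.
Set
\[
s(t):=\ell+A+C_1R^{\frac34}\int_1^t\tau^{-\frac{16}{15}}d\tau ,
\]
so that $s\le R/2$ for large $R$.
Let $t_1\in[1,T]$ be the largest time up to which $u=0$ for $x>s(t)$.
Suppose that $t_1<T$.
Lemma \ref{lem:barrier}, applied to a line of slope $A$, shows that $u=0$ for $x>s(t)+\frac12T^{-2}$ when $t-t_1$ is small.
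The oscillation bound then gives $|u|\le\dot s$ for $x>s(t)$, and Lemma \ref{lem:barrier} contradicts the choice of $t_1$.
Hence $u(T,x)=0$ for $x>R/2$, and \eqref{boot} holds with $T+R/(2A)$ in place of $T$.
Thus it holds for every $T$.
\end{proof}

\section{Characteristics} \label{S:char}

A generalized characteristic is a Lipschitz curve with $u(t,\gamma+)\le\dot\gamma\le u(t,\gamma-)$ almost everywhere.
We use the following facts from Dafermos \cite{Daf77}.
Such a curve issues forward from every point, and two of them that meet at a positive time coincide afterwards.
Each point $(t_1,x_1)$ with $t_1>0$ has a minimal backward characteristic $\gamma$, which we simply call its backward characteristic.
It satisfies
\[
\ddot\gamma=p(t,\gamma), \qquad \dot\gamma(t)=u(t,\gamma(t)\pm)\quad(0<t<t_1), \qquad \dot\gamma(t_1)=u(t_1,x_1-),
\]
and $\dot\gamma(0)=0$ if $\gamma(0)<-\ell$.
In \cite{Daf77} the source is smooth.
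The proofs integrate the equation over thin strips along $\gamma$, and they apply to our source $p$.
Indeed, $p$ is locally Lipschitz, since $p_x=u$ and
\begin{equation} \label{pt}
p_t=-\frac12u^2-\int_x^\infty p\,dy .
\end{equation}

\begin{lem} \label{lem:jacobi}
Let $\gamma$ be the backward characteristic of $(t_1,x_1)$.
Then $x_1\ge\gamma(0)-2A-2$.
If $\gamma(0)<-\ell$, then the solution to $\ddot\phi=\dot\gamma\phi$ with $\phi(0)=1$, $\dot\phi(0)=0$ is positive on $[0,t_1)$.
\end{lem}

\begin{proof}
Let $\gamma_j$ be the backward characteristic of $(t_1,x_1-1/j)$.
Then $\gamma_j\to\gamma$, and $d_j:=\gamma-\gamma_j$ is positive on $(0,t_1]$.
We have $\ddot d_j=U_jd_j$, where $U_j$ is the mean of $u$ between the two curves.
Thus $U_j\to\dot\gamma$ boundedly on $(0,t_1)$.
After we normalize its Cauchy data, $d_j$ converges along a subsequence to a nontrivial solution $\phi\ge0$ of $\ddot\phi=\dot\gamma\phi$.
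Such a solution is positive on $(0,t_1)$.
If $\gamma(0)<-\ell$, then $\dot d_j(0)=0$, which proves the second assertion.

In all cases,
\[
\int_0^{t_1}(\dot f^2+\dot\gamma f^2)dt=\int_0^{t_1}(\dot f-f\dot\phi/\phi)^2dt\ge0
\]
for $f\in C_0^\infty(0,t_1)$.
By density, the left hand side is nonnegative on $H^1_0(0,t_1)$.
The choice $f=\min\{t,1,t_1-t\}$ gives the first assertion.
\end{proof}

Let $\sigma$ be a forward generalized characteristic with $\sigma(0)=-\ell-1$.
The backward characteristic of a point to the left (right) of $\sigma$ satisfies $\gamma(0)\le-\ell-1$ (respectively $\gamma(0)\ge-\ell-1$).
By Lemma \ref{lem:jacobi} and Proposition \ref{prop:local}, $\sigma$ is bounded.
For $y<-\ell$, let $X(t,y)$ solve
\[
X_{tt}=p(t,X), \qquad X(0,y)=y, \qquad X_t(0,y)=0 .
\]

\begin{lem} \label{lem:smooth}
In the region $x<\sigma(t)$, the function $u$ and all its $x$-derivatives are $C^1$.
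The same is true for the initial point $y(t,x)$ of the backward characteristic, and
\begin{equation} \label{label}
y_t+uy_x=0, \qquad y_x^3=1-3u_{xx}>0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\gamma$ be the backward characteristic of a point $(t_1,x_1)$ in this region, and let $y_1:=\gamma(0)$.
It suffices to consider $t<t_1$ and $x\le\gamma(t)$.
Since $|p_x|\le A$, the functions $X$ and $X_t$ are uniformly Lipschitz in $y$ for $t\le t_1$.
Let $t_*\in(0,t_1]$ be the supremum of the times up to which $X_y$ is bounded below by a positive constant for $y\le y_1$.

For $t<t_*$, the backward characteristic of each point $x<\gamma(t)$ is one of the curves $X(\cdot,y)$ with $y\le y_1$.
Hence $u(t,X)=X_t$, and $u$ is Lipschitz in $x$.
Then $p$ is $C^{1,1}$ in $x$, so that $X$ and $X_t$ are $C^{1,1}$ in $y$.
Iterating, we obtain the asserted regularity for $t<t_*$.
By \eqref{OH},
\[
(\partial_t+u\partial_x+3u_x)(1-3u_{xx})=0, \qquad X_{yt}=u_xX_y ,
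\]
which gives \eqref{label}.

It remains to show that $t_*=t_1$.
From $u_{xx}\le\frac13$ and $|u|\le A$, we get
\[
u_x(t,x)\ge\min\{u_x(t,\gamma(t)),-2A\}-\tfrac13 .
\]
Here $u_x(t,\gamma(t))=\dot\phi/\phi$, with $\phi$ as in Lemma \ref{lem:jacobi}.
If $t_*<t_1$, then $u_x$ is bounded below up to $t_*$.
Thus $X_y\ge c>0$ up to $t_*$, and $X_y\ge c/2$ for a short time afterwards, which is a contradiction.
\end{proof}

The curve $\sigma$ may be a shock that absorbs characteristics from the left for all time.
We show that it does not absorb all of them.

\begin{lem} \label{lem:survive}
There is $y_0<-\ell$ such that $\gamma_0(t):=X(t,y_0)$ is a bounded characteristic with $\gamma_0<\sigma$ for all $t\ge0$.
Moreover, $|u_x(t,\gamma_0(t))|\lesssim t^{-\frac25}$ for $t\ge1$.
\end{lem}

\begin{proof}
Let $h:=t^{-\frac45}$ for $t\ge1$.
If $x\le\sigma-h$, then $u(x\pm h)-u(x)\le\pm hu_x(x)+h^2/6$.
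By \eqref{osc},
\begin{equation} \label{slope}
|u_x(t,x)|\lesssim_Rt^{-\frac25} \quad\text{for } -R\le x\le\sigma(t)-h .
\end{equation}
Set $\bar y(t):=\int_1^2y(t,\sigma-\vartheta h)d\vartheta$ and $I:=[\sigma-2h,\sigma-h]$.
On $I$ we have $|\dot\sigma-u|+|\dot h|\lesssim t^{-\frac65}$.
Thus \eqref{label}, Jensen's inequality, and \eqref{slope} give
\[
|\bar y'(t)|\lesssim t^{-\frac65}\frac1h\int_Iy_x\,dx\le t^{-\frac65}\Big(\frac1h\int_I(1-3u_{xx})dx\Big)^{\frac13}\lesssim t^{-\frac65+\frac2{15}}=t^{-\frac{16}{15}}.
\]
Hence $\bar y$ is bounded.
Take $y_0<\inf\bar y$.
Then $y_0<y(t,\sigma-h)$ for all $t\ge1$, so that $\gamma_0$ is a characteristic with $\gamma_0<\sigma-h$.
It is bounded below by Lemma \ref{lem:jacobi}, and \eqref{slope} applies to it.
\end{proof}

For $t,z\ge0$ and $y=y_0-z$, we set
\[
\xi:=X(t,y)-y, \qquad U:=\xi_t=u(t,X), \qquad \phi:=X_y, \qquad w:=u_x(t,X).
\]
By Lemma \ref{lem:smooth}, these functions of $(t,z)$ satisfy
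\begin{equation} \label{tz}
\phi_t=w\phi, \qquad w_t+w^2=U, \qquad w_z=\tfrac13(\phi^{-2}-\phi),
\end{equation}
with $\xi=U=w=0$ and $\phi=1$ at $t=0$.

\begin{prop} \label{prop:signal}
On the line $z=0$, the functions $U$ and $w$ tend to zero as $t\to\infty$, and
\begin{equation} \label{signal}
\int_\tau^\infty U_t^2\,dt\lesssim\tau^{-2}, \qquad \int_\tau^\infty U^2dt\lesssim\tau^{-1} \qquad(\tau\ge1).
\end{equation}
Moreover, $|\xi|\lesssim1$ for all $t,z\ge0$, and $\int_{-\infty}^{\gamma_0(t)-1}u_x^2\,dx\lesssim1$.
\end{prop}

\begin{proof}
Let first $z=0$.
We know that $|U|\lesssim t^{-\frac45}$ and $|w|\lesssim t^{-\frac25}$.
By \eqref{tz},
\begin{equation} \label{xi}
\xi=w+\int_0^tw^2dt' .
\end{equation}
Since $\gamma_0$ is bounded, $w(\cdot,0)\in L^2(0,\infty)$.
We integrate \eqref{energy} over $x>\gamma_0(t)$ and use $p=U_t$ on $\gamma_0$ and \eqref{tz}.
This gives
\begin{equation} \label{flux}
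-\frac d{dt}\int_{\gamma_0}^\infty u^2dx\ge U_t^2+\frac13U^3=\frac23U_t^2+\frac13(U_t-Uw)^2+\frac13(U^2w)_t .
\end{equation}
By \eqref{localdecay}, $\int_\tau^\infty(U_t^2+(U_t-Uw)^2)dt\lesssim\tau^{-2}$.
The second bound in \eqref{signal} follows from $U^2=(Uw)_t-w(U_t-Uw)$.

Next, $H:=\frac13(2\phi+\phi^{-2}-3)\ge0$ satisfies $H_t+(w^2)_z=0$.
Hence
\[
\int_0^zH(t,z')dz'+\int_0^tw(t',z)^2dt'\le\|w(\cdot,0)\|_{L^2}^2 .
\]
By \eqref{xi}, $\xi$ is bounded above, and it is bounded below by Lemma \ref{lem:jacobi}.
Since $3u_{xx}=1-\phi^{-3}$, we have $H/\phi\ge c\min\{u_{xx}^2,|u_{xx}|\}$.
Thus $u_{xx}$ is bounded in $L^1+L^2$ on $(-\infty,\gamma_0(t))$.
As $u$ is bounded in $L^2\cap L^\infty$, integration by parts with a cutoff gives the last bound.
\end{proof}

\section{Scattering data} \label{S:scat}

By \eqref{tz}, the two linear systems
\begin{equation} \label{lax}
\begin{aligned}
\partial_t(f_1,f_2,f_3)&=(f_2,\ wf_2+f_3,\ \lambda^3f_1-wf_3),\\
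\partial_z(f_1,f_2,f_3)&=-\tfrac13(\lambda^{-3}\phi f_3,\ \phi f_1,\ \phi^{-2}f_2)
\end{aligned}
\end{equation}
are compatible for every $\lambda\ne0$.
We identify a solution with its first component $f$, which satisfies
\begin{equation} \label{third}
f_{ttt}=Uf_t+\lambda^3f .
\end{equation}
A solution to \eqref{third} on $z=0$ extends uniquely to a solution to \eqref{lax}.
Let $\Phi(\lambda)=\Phi(t,z,\lambda)$ be the solution with $(f_1,f_2,f_3)=(1,\lambda,\lambda^2)e^{-z/(3\lambda)}$ at $t=0$.
Set
\[
\theta(\lambda):=\lambda t-\frac z{3\lambda}, \qquad \omega:=e^{2\pi i/3}, \qquad S:=\Big\{\mu\ne0:|\arg\mu|\le\frac\pi3\Big\}.
\]
Then $\Phi(\lambda)e^{-\theta(\lambda)}$ is an entire function of $\lambda$.

We first reduce \eqref{third} to an integral equation.
Write $\partial_t^if=\sum_{j=0}^2(\omega^j\lambda)^ic_j$ for $i=0,1,2$.
Then $c_t=(\lambda\Omega+\lambda^{-1}U\mathcal K)c$, where $\Omega:=\diag(1,\omega,\omega^2)$ and $\mathcal K_{jl}:=\omega^{j+l}/3$.
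Define $G_{jj}:=0$ and $G_{jl}:=\mathcal K_{jl}/(\omega^l-\omega^j)$ for $j\ne l$, and substitute
\[
c=e^{\lambda t+\xi/(3\lambda)}e^{\lambda^{-2}UG}g .
\]
The off-diagonal terms of order $\lambda^{-1}$ cancel.
For $\lambda$ away from zero, we obtain
\begin{gather}
g(t)=\mathcal E(t,t_0)g(t_0)+\int_{t_0}^t\mathcal E(t,s)\mathcal V(s)g(s)ds, \qquad
\mathcal V=-\lambda^{-2}U_tG+O(|\lambda|^{-3}U^2), \label{volterra}\\
\mathcal E(t,s):=\exp\Big(\lambda(t-s)(\Omega-I)+\frac{\xi(t)-\xi(s)}{3\lambda}(\Omega^{-1}-I)\Big). \notag
\end{gather}
The matrix $\mathcal E$ fixes $\bm e:=(1,0,0)^T$.
It is bounded if $\lambda\in S$ and $s\le t$, and also if $-\lambda\in S$ and $s\ge t$.

The function $e^{z/(3\lambda)}\Phi(\lambda)$ corresponds to $g(0)=\bm e$.
For fixed $(t,z)$, we thus have $g=\bm e+O(|\lambda|^{-2})$ as $\lambda\to\infty$ in $S$.
On the positive axis the error is $O(\lambda^{-3})$, because $G_{00}=0$ and the other two entries of $\mathcal E$ are $O(e^{-\lambda(t-s)})$.
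Since $G_{10}+G_{20}=-\frac13$, we get
\begin{equation} \label{reconstruct}
\log\big(\Phi(\lambda)e^{-\theta(\lambda)}\big)=\frac\xi{3\lambda}-\frac U{3\lambda^2}+O(\lambda^{-3}) \quad\text{as }\lambda\to+\infty .
\end{equation}

On $z=0$, \eqref{signal} gives $\int_\tau^\infty|\mathcal V|dt\lesssim|\lambda|^{-2}\tau^{-\frac12}$.
For $\mu\in S$, let $J(\mu)$ be the unique solution with $\lambda=-\mu$ and $g(t)\to\bm e$ as $t\to\infty$ on $z=0$.
With $\bm a(\mu):=g(0)=(a,b_+,b_-)^T$, we have
\begin{equation} \label{Jexp}
J(\mu)=a(\mu)\Phi(-\mu)+b_+(\mu)\Phi(-\omega\mu)+b_-(\mu)\Phi(-\bar\omega\mu).
\end{equation}
The function $\bm a$ is continuous on $S$ and holomorphic in its interior.
It equals $\bm e+O(|\mu|^{-2})$ at infinity, and $J(\bar\mu)=\overline{J(\mu)}$.

The next lemma excludes eigenvalues and spectral singularities.
It is a positivity argument of the Gantmacher--Krein type, as is familiar for the cubic string (cf. \cite{LS05}).

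\begin{lem} \label{lem:cone}
For all $\mu\in S$, we have $a(\mu)\ne0$ and $|b_\pm(\mu)|\le2|a(\mu)|$.
\end{lem}

\begin{proof}
Since $\bm a\ne0$, it suffices to prove the inequality.
By symmetry and continuity, we may assume that $\vartheta:=\arg\mu\in(0,\frac\pi3]$.
On $z=0$, set
\[
F_1:=J,\qquad F_2:=-J_t,\qquad F_3:=J_{tt}-wJ_t,\qquad F_{j+3}:=\mu^3F_j .
\]
Then $-\partial_tF_j=F_{j+1}+w_jF_j$, where $w_j\in\{0,\pm w\}$ is real.
Hence $Q_{ij}:=\Im(\overline{F_i}F_j)$ satisfies
\[
-\partial_tQ_{ij}=(w_i+w_j)Q_{ij}+Q_{i+1,j}+Q_{i,j+1}.
\]
We have $Q_{ii}=0$, $Q_{i,i+3}=|F_i|^2\Im\mu^3\ge0$, and $Q_{i+3,j+3}=|\mu|^6Q_{ij}$.
Thus the six functions $Q_{ij}$ with $1\le i\le3$ and $j-i\in\{1,2\}$ solve, backward in time, a cooperative linear system with a nonnegative source.
They are positive for large $t$, because $F_{j+1}/F_j\to\mu$.
Therefore they are positive for all $t\ge0$.

It follows that $\alpha_j:=\arg(F_{j+1}/F_j)\in(0,\pi)$, and $\alpha_1+\alpha_2+\alpha_3=3\vartheta$ by continuity in $t$.
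The arguments of the three numbers $F_1$, $F_2/\mu$, $F_3/\mu^2$ differ pairwise by $|\alpha_j-\vartheta|\le\frac{2\pi}3$.
So the modulus of their sum is at least half the sum of their moduli.
At $t=0$, their sum is $3a$, and the sum of their moduli is at least $3|b_\pm|$.
\end{proof}

We set $\rho_\pm:=b_\pm/a$ and define the reflection coefficient
\[
r(k):=\rho_+(ke^{-i\pi/3}), \qquad 0\le\arg k\le\tfrac\pi3 .
\]
It is bounded, and it is holomorphic in the interior of this sector.

\begin{lem} \label{lem:approx}
Let $k_*>0$.
For $|k|\ge k_*$, the function $r$ is H\"older continuous of order $\frac12$, and $r=O(|k|^{-2})$.
For large $\tau$, there is a holomorphic function $r_\tau$ on $\{\Re k\ge k_*,\ |\Im k|\le1/\tau\}$ such that
\[
|r_\tau(k)|\lesssim|k|^{-2}, \quad |r_\tau(k)-r(\Re k)|\lesssim\tau^{-\frac12}, \quad \|k^2(r-r_\tau)\|_{L^2(k_*,\infty)}\lesssim\tau^{-1},
\]
and $\|k^2r_\tau\|_{L^2}\lesssim1$ on every horizontal half-line in this set.
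The constants depend on $k_*$.
\end{lem}

\begin{proof}
Let $S_*:=S\cap\{|\mu|\ge k_*\}$.
Define $\bm a_\tau$ and $r_\tau$ in the same way as $\bm a$ and $r$, with $\mathcal V$ replaced by $\bm1_{[0,\tau]}\mathcal V$.
Then $\bm a_\tau$ is holomorphic for $\mu\ne0$.
Since $|a|$ is bounded below on $S_*$, it suffices to prove the corresponding estimates for $\bm a-\bm e$ and $\bm a_\tau-\bm e$.

Within distance $2/\tau$ of $S_*$, the matrix $\mathcal E(t,s)$ is bounded for $0\le t\le s\le2\tau$.
There, Gronwall's inequality gives
\[
|\bm a_\tau-\bm e|\lesssim|\mu|^{-2}, \qquad |\bm a_{2\tau}-\bm a_\tau|\lesssim\tau^{-\frac12}.
\]
By Cauchy's estimate and dyadic summation, $|\partial_\mu\bm a_\tau|\lesssim\tau^{\frac12}$ within distance $1/\tau$ of $S_*$.
Also, $|\bm a-\bm a_\tau|\lesssim\tau^{-\frac12}$ on $S_*$.
These bounds imply the H\"older continuity and the pointwise estimates.

Now let $\lambda=-\mu=\omega k$ with $k\ge k_*$.
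By \eqref{volterra} and \eqref{signal},
\[
|\bm a-\bm a_\tau|\lesssim|g(\tau)-\bm e|\lesssim k^{-2}\Big|\int_\tau^\infty\mathcal E(\tau,s)G\bm e\,U_t(s)ds\Big|+k^{-3}\tau^{-1}.
\]
The two relevant entries of $\mathcal E(\tau,s)$ are $e^{i\sqrt3k(s-\tau)}$ and $e^{-(1-\omega)k(s-\tau)}$, each multiplied by a factor $\exp(c(\xi(\tau)-\xi(s))/k)$ with a constant $c\in\C$.
We expand this factor in its power series, recalling that $\xi$ is bounded.
The Fourier and Laplace transforms are bounded on $L^2$.
Hence the $L^2(k_*,\infty)$ norm of the integral is $O(\|U_t\|_{L^2(\tau,\infty)})=O(\tau^{-1})$.
The same argument on $[0,\tau]$, where $|s\,\Im k|\le1$, gives the last assertion.
\end{proof}

For $\mu$ in the interior of $S$, define
\begin{gather*}
\Psi(\mu):=\Phi(\mu), \qquad \Psi(-\mu):=J(\mu)/a(\mu),\\
\Psi(\omega^{\pm1}\mu):=\Phi(\omega^{\pm1}\mu)-\rho_\pm(\mu)\Phi(\mu) \quad\text{if } \pm\Im\mu<0 .
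\end{gather*}
Then $m(\lambda):=\Psi(\lambda)e^{-\theta(\lambda)}$ is holomorphic off the four rays $\arg\lambda=\pm\alpha$, where $\alpha\in\{\frac\pi3,\frac{2\pi}3\}$.
For $|\arg k|<\frac\pi6$, we set
\[
M_\alpha(k):=\big(m(ke^{-i\alpha}),\,m(ke^{i\alpha})\big), \qquad \Theta(k):=\sqrt3\Big(kt+\frac z{3k}\Big),
\]
and $r_{\pi/3}:=-r$, $r_{2\pi/3}:=r$.

\begin{prop} \label{prop:RH}
We have $|r(k)|<1$ for $k>0$.
For fixed $(t,z)$, the function $m$ is bounded and tends to $1$ as $|\lambda|\to\infty$.
For $k>0$, the boundary values from $\pm\Im k>0$ satisfy
\begin{equation} \label{jump}
M_{\alpha,+}=M_{\alpha,-}\mat10{-\bar r_\alpha e^{i\Theta}}1\mat1{r_\alpha e^{-i\Theta}}01 .
\end{equation}
\end{prop}

\begin{proof}
We work on $z=0$, and primes denote $t$-derivatives.
If $f$ and $\wt f$ solve \eqref{third}, then $[f,\wt f]:=f'\wt f''-f''\wt f'$ satisfies
\[
[f,\wt f]'=-\lambda^3(f\wt f'-f'\wt f),
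\]
and it solves \eqref{third} with $-\lambda$ in place of $\lambda$.
Comparing Cauchy data, we find for distinct cube roots $\lambda_1,\lambda_2$ of $\lambda^3$ that
\begin{equation} \label{wronsk}
[\Phi(\lambda_1),\Phi(\lambda_2)]=\lambda_1\lambda_2(\lambda_2-\lambda_1)\Phi(\lambda_1+\lambda_2).
\end{equation}
Let $k>0$ and $\mu:=ke^{-i\pi/3}$, so that $\bar\mu=\omega\mu$, $\mu+\bar\mu=k$, and $\mu^{-1}+\bar\mu^{-1}=k^{-1}$.
The behavior as $t\to\infty$ shows that $[J(\mu),J(\bar\mu)]=k^2(\mu-\bar\mu)J(k)$.
Comparing the coefficients of $\Phi(-k)$, we obtain
\[
|a(\mu)|^2-|b_+(\mu)|^2=a(k).
\]
The right hand side never vanishes and tends to $1$ as $k\to\infty$.
Hence $|r|<1$.

Next, if $f$ solves \eqref{third} and $\wt f$ solves it with $-\lambda$, then $f''\wt f'-f'\wt f''-\lambda^3f\wt f$ is constant.
For $\Phi(\lambda_1)$ and $\Phi(-\lambda_2)$, this constant is $-3\lambda^3$ if $\lambda_1=\lambda_2$, and zero otherwise.
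For $J(\mu)$ and $J(k)$ it is zero, since both decay.
By \eqref{Jexp},
\begin{equation} \label{orth}
\rho_+(k)+r(k)\rho_-(k)+\rho_-(\mu)=0 .
\end{equation}
Let $\Psi^{\rm l}$ and $\Psi^{\rm r}$ be the boundary values on a ray from the left and the right in the $\lambda$-plane.
For $\lambda=ke^{i\alpha}$, we have
\[
\Psi^{\rm l}(\lambda)=\Psi^{\rm r}(\lambda)+r_\alpha(k)\Psi^{\rm r}(\bar\lambda).
\]
For $\alpha=\frac\pi3$ this is the definition of $\Psi$, and for $\alpha=\frac{2\pi}3$ it follows from \eqref{Jexp} and \eqref{orth}.
Since $\theta(\lambda)-\theta(\bar\lambda)=i\Theta(k)$, this relation and its complex conjugate give \eqref{jump}.

In each sector, $\Psi(\lambda)$ is a combination, with bounded coefficients, of functions $\Phi(\lambda')$ with $|\lambda'|=|\lambda|$ and $\Re\lambda'\ge\Re\lambda$.
For these, $\Re(\theta(\lambda')-\theta(\lambda))\le2t|\lambda|$.
Thus $m$ is bounded on bounded sets.
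Finally, on $z=0$ we have $\lambda^{-j}e^{-\lambda t}\partial_t^j\Psi(\lambda)\to1$ as $|\lambda|\to\infty$ for $j=0,1,2$.
In $\pm S$ this follows from \eqref{volterra}.
In the two remaining sectors it then follows from
\[
[\Psi(-\mu),\Phi(-\bar\omega\mu)]=(\bar\omega-\omega)\mu^3\,\Psi(\omega\mu) \qquad(\Im\mu<0),
\]
which is a consequence of \eqref{wronsk}, and from its conjugate; note that $-\bar\omega\mu\in S$.
In the variables $(f_1,f_2/\lambda,f_3/\lambda^2)$, the second system in \eqref{lax} has coefficients $O(|\lambda|^{-1})$.
Hence $m\to1$ for every $z$.
\end{proof}

\section{Steepest descent} \label{S:sd}

Set
\[
\nu(k):=-\frac1{2\pi}\log(1-|r(k)|^2), \qquad k_0:=\sqrt{\frac z{3t}} .
\]
Then $\Theta'(k_0)=0$, $\Theta(k_0)=2\sqrt{tz}$, and $\Theta''(k_0)=2\sqrt3\,t/k_0$.

\begin{prop} \label{prop:sd}
There is a function $W_0$ on $(0,\infty)$, locally H\"older continuous of order $\frac14$, with $|W_0(k)|^2=\frac{9\sqrt3}2k^3\nu(k)$, such that for $0<\kappa<\frac1{10}$,
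\begin{align*}
U(t,z)&=\frac2{\sqrt t}\Re\Big\{W_0(k_0)e^{-2i\sqrt{tz}-i\nu(k_0)\log t}\Big\}+O(t^{-\frac12-\kappa}),\\
\xi(t,z)&=6\sqrt3\int_{k_0}^\infty\nu(k)dk+O(t^{-\frac12})
\end{align*}
as $t\to\infty$, uniformly for $k_0$ in compact subsets of $(0,\infty)$.
\end{prop}

\begin{proof}
We follow \cite{DZ93}, but we use thin lenses because $r$ has little regularity.
Let
\[
\nu_0:=\nu(k_0), \qquad h:=t^{-\frac25}, \qquad \tau:=t^{\frac12+\kappa}.
\]

\emph{Step 1: conjugation.}
Define
\[
\log d(\lambda):=i\sum_\alpha\int_{k_0}^\infty\Big(\frac1{k-\lambda e^{-i\alpha}}-\frac1{k-\lambda e^{i\alpha}}\Big)\nu(k)dk .
\]
The real part is a sum of Poisson integrals, so $d^{\pm1}$ is bounded.
We have $d(-\lambda)=d(\lambda)^{-1}$, $d(\bar\lambda)=\overline{d(\lambda)}$, and $d\to1$ at infinity.
As $\nu=O(k^{-4})$,
\begin{equation} \label{dexp}
\log d(\lambda)=\frac{2\sqrt3}\lambda\int_{k_0}^\infty\nu\,dk+O(\lambda^{-3}) \quad\text{as }\lambda\to+\infty .
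\end{equation}
The quotient $\Delta(k):=d(ke^{-i\alpha})/d(ke^{i\alpha})$ is the same for both $\alpha$, and it has modulus one on $(0,k_0)$.
By the Plemelj--Privalov theorem,
\begin{equation} \label{Delta}
\Delta(k)=e^{i\varphi(k_0)}(k_0-k)^{2i\nu_0}\big(1+O(|k-k_0|^{\frac12})\big)
\end{equation}
near $k_0$.
Here $\varphi(k_0)$ is real, and it is the sum of $-2\int_0^1(\nu(k_0+s)-\nu(k_0))\frac{ds}s$ and a locally Lipschitz function.
Thus it is locally H\"older continuous of order $\frac14$.

Let $\wt M_\alpha$ be formed from $m/d$ as $M_\alpha$ is formed from $m$, and let $\mathcal Q:=\Delta e^{-i\Theta}$.
By \eqref{jump} and Plemelj's formula, $\wt M_{\alpha,+}=\wt M_{\alpha,-}T_-^{-1}T_+$, where
\begin{align*}
T_+&=\mat1{r_\alpha\mathcal Q}01, & T_-&=\mat10{\bar r_\alpha\mathcal Q^{-1}}1 &&(k<k_0),\\
T_+&=\mat10{\frac{-\bar r_\alpha}{1-|r|^2}\mathcal Q_+^{-1}}1, & T_-&=\mat1{\frac{-r_\alpha}{1-|r|^2}\mathcal Q_-}01 &&(k>k_0).
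\end{align*}

\emph{Step 2: lenses.}
We extend $T_\pm$ holomorphically to
\[
\mathcal R_\pm:=\big\{|\Re k-k_0|>h,\ 0<\pm\Im k<\min\{1/\tau,\Re k/2\}\big\}.
\]
For $\Re k<k_0$, we use $r(k)$ in $T_+$ and $\overline{r(\bar k)}$ in $T_-$.
For $\Re k>k_0$, we first replace $r$ and $\bar r$ by $r_\tau(k)$ and $\overline{r_\tau(\bar k)}$ from Lemma \ref{lem:approx}.
The denominators stay away from zero by that lemma.
Let $\wh M_\alpha:=\wt M_\alpha T_\pm^{-1}$ in $\mathcal R_\pm$, and $\wh M_\alpha:=\wt M_\alpha$ elsewhere.
Since
\[
\Im\Theta(k)=\sqrt3\,t\,(1-k_0^2/|k|^2)\Im k,
\]
the extended factors are bounded.
The jump matrix of $\wh M_\alpha$ is $I$ on $(0,k_0-h)$ and $I+O(|r-r_\tau|)$ on $(k_0+h,\infty)$.
On the non-real horizontal and slanted sides of $\mathcal R_\pm$, it is $I+O(|r|e^{-cth/\tau})$ or $I+O(|r_\tau|e^{-cth/\tau})$, with $r$ and $r_\tau$ evaluated at $k$ or $\bar k$.
Note that $th/\tau=t^{\frac1{10}-\kappa}$.
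The remaining jumps lie on the set $\Sigma$ that consists of $[k_0-h,k_0+h]$ and the vertical sides.

\emph{Step 3: the local model.}
Set
\[
\zeta:=\Theta''(k_0)^{\frac12}(k-k_0), \qquad r_\alpha^0:=r_\alpha(k_0)e^{i\varphi(k_0)-i\Theta(k_0)}\Theta''(k_0)^{-i\nu_0}.
\]
Let $T^0_\pm$ be obtained from $T_\pm$ by replacing $r_\alpha$ with $r_\alpha^0$, and $\mathcal Q$ with $(-\zeta)^{2i\nu_0}e^{-i\zeta^2/2}$.
We use the parabolic cylinder solution of \cite{Its81, DZ93}, which has the following properties.
It is a matrix function $P(\zeta)$, holomorphic off $\R$, with $\det P=1$ and $P_+=P_-(T^0_-)^{-1}T^0_+$.
After multiplication on the right by $(T^0_\pm)^{-1}$ in the sectors $0<\pm\Im\zeta<|\Re\zeta|$, it is bounded and equals
\begin{equation} \label{model}
I+\frac1\zeta\mat0{r^0_\alpha b(\nu_0)}{\overline{r^0_\alpha b(\nu_0)}}0+O(|\zeta|^{-2})
\end{equation}
as $\zeta\to\infty$.
Here $b$ is a smooth function on $[0,\infty)$, and $|r^0_\alpha b(\nu_0)|^2=\nu_0$.
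The bounds are uniform for $r_\alpha^0$ in compact subsets of the unit disc.

Let $\wh P:=P(T^0_\pm)^{-1}$ in $\mathcal R_\pm$, and $\wh P:=P$ elsewhere.
It is bounded.
On the circle $|k-k_0|=k_0/4$ it has the expansion \eqref{model}, because there $T^0_\pm=I+O(e^{-ct/\tau})$ in the part of the sectors outside $\mathcal R_\pm$.
By \eqref{Delta}, Lemma \ref{lem:approx}, and Taylor's formula for $\Theta$, the jump matrices of $\wh M_\alpha$ and $\wh P$ on $\Sigma$ differ by
\[
O(h^{\frac12}+\tau^{-\frac12}+th^3)=O(t^{-\frac15}).
\]
Inside the circle, we replace $\wh M_\alpha$ by $\wh M_\alpha\wh P^{-1}$.

\emph{Step 4: the error.}
The four sectors $|\arg\lambda\mp\alpha|<\frac\pi6$ are disjoint.
Therefore these changes turn $m/d$ into a bounded, sectionally holomorphic scalar function $m^\sharp(\lambda)$.
It tends to $1$ at infinity, and it equals $m/d$ near the positive axis.
On its jump contour $\Gamma$,
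\[
m^\sharp_+(\lambda)-m^\sharp_-(\lambda)=q_1(\lambda)m^\sharp_-(\lambda)+q_2(\lambda)m^\sharp_-(\lambda^*), \qquad (ke^{\pm i\alpha})^*:=ke^{\mp i\alpha}.
\]
Let $\Gamma_0$ be the union of the four circles.
By Steps 2 and 3 and Lemma \ref{lem:approx}, $q=(q_1,q_2)$ satisfies
\[
\|q\|_{L^\infty(\Gamma)}\lesssim t^{-\frac15}, \quad \|\lr\lambda q\|_{L^2(\Gamma)}\lesssim t^{-\frac25}, \quad \|\lr\lambda q\|_{L^1(\Gamma\setminus\Gamma_0)}\lesssim t^{-\frac35}+\tau^{-1}.
\]
The function $m^\sharp-1$ is the Cauchy integral of its jump.
Since $\Gamma$ consists of a fixed number of segments, half-lines, and circles, the Cauchy operators are uniformly bounded on $L^2(\Gamma)$.
Hence $\|m^\sharp_--1\|_{L^2(\Gamma)}\lesssim t^{-\frac25}$ for large $t$.
As $\lambda\to+\infty$, we have $m^\sharp=1+m_1\lambda^{-1}+m_2\lambda^{-2}+o(\lambda^{-2})$, where
\[
m_j=-\frac1{2\pi i}\int_\Gamma\lambda^{j-1}(m^\sharp_+-m^\sharp_-)d\lambda=-\frac1{2\pi i}\int_{\Gamma_0}\lambda^{j-1}(q_1+q_2)d\lambda+O(\tau^{-1}).
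\]
Set $B:=r^0_{2\pi/3}b(\nu_0)\Theta''(k_0)^{-\frac12}$.
By \eqref{model} and the residue theorem,
\[
m_j=2k_0^{j-1}\Re\big\{(e^{2\pi ij/3}-e^{\pi ij/3})B\big\}+O(\tau^{-1}).
\]
Comparing with \eqref{reconstruct} and \eqref{dexp}, we obtain
\[
\xi=6\sqrt3\int_{k_0}^\infty\nu\,dk+3m_1, \qquad U=-3m_2+\frac32m_1^2=6\sqrt3\,k_0\Re(iB)+O(\tau^{-1}).
\]
This proves the proposition, with
\[
W_0(k):=3\sqrt3\,ik\,r(k)b(\nu(k))e^{i\varphi(k)}\big(2\sqrt3/k\big)^{-\frac12-i\nu(k)}. \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm}} \label{S:proof}

Existence and uniqueness were shown in Lemma \ref{lem:wp}.
Part (i) follows from Proposition \ref{prop:local}, Lemma \ref{lem:smooth}, and the boundedness of $\sigma$.

Let $v=x/t\in K$ with $t$ large, and set $k_v:=\sqrt{|v|/3}$.
Then $u(t,x)=U(t,z)$, where $z=|x|+y_0+\xi(t,z)$.
Since $\xi$ is bounded, $k_0=k_v+O(t^{-1})$.
By Proposition \ref{prop:sd},
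\[
2\sqrt{tz}=2\sqrt{t|x|}+\varphi_1(v)+O(t^{-\frac12}), \qquad \varphi_1(v):=|v|^{-\frac12}\Big(y_0+6\sqrt3\int_{k_v}^\infty\nu\,dk\Big).
\]
We define $W(v):=W_0(k_v)e^{-i\varphi_1(v)}$.
Then $\nu(k_v)=\frac23|v|^{-\frac32}|W(v)|^2$, and \eqref{pointwise} follows from Proposition \ref{prop:sd} and the H\"older continuity of $W_0$ and $\nu$.
Formula \eqref{pointwise} determines $W(v)$ on each ray, so $W$ is unique.

The boundedness of $\xi$ and Proposition \ref{prop:sd} also give
\[
\int_{\R_-}v^{-2}|W(v)|^2dv=3\sqrt3\int_0^\infty\nu\,dk<\infty .
\]
Moreover, $\int_1^\infty k^4\nu\,dk<\infty$ by Lemma \ref{lem:approx}.
This proves \eqref{H2}.

By \eqref{H2} and \eqref{pointwise}, the limit \eqref{L2} follows once we show that, for $0<\delta<1$,
\begin{equation} \label{tight}
\limsup_{T\to\infty}\Big(\int_{-\infty}^{-T/\delta}u(T,x)^2dx+\int_{-\delta T}^\infty u(T,x)^2dx\Big)\lesssim\delta^{\frac12}.
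\end{equation}
For the first integral, we test \eqref{energy} with a cutoff that equals one for $x\le-T/\delta$ and zero for $x\ge-T/(2\delta)$.
By \eqref{unif}, the flux is bounded in $L^1(\R)$, so the integral is $O(\delta)$.

For the second integral, let $\chi:=e^{x/(\delta T)}$, $E:=\int\chi u^2dx$, and $N:=\int\chi p^2dx$.
Below, $o(1)$ refers to $T\to\infty$ and is uniform for $T/2\le t\le T$.
Fix a smooth cutoff $0\le\eta\le1$ that equals one near $-\infty$ and is supported in $x<\inf\gamma_0-1$.
By \eqref{localdecay}, $u$ and $p$ tend to zero uniformly on $\{\eta\ne1\}$, and they vanish for $x\ge R_1$.
We apply \eqref{cubicid} with the weight $\chi\eta$, on whose support $u_{xx}\le\frac13$.
This gives $\int\chi u^3dx\le\frac13N+o(1)$.
By \eqref{energy},
\[
E(T)+\frac1{2\delta T}\int_t^TN\,dt'\le E(t)+o(1).
\]
Since $E(T/2)\lesssim1$, there is $t\in[T/2,T]$ with $N(t)\lesssim\delta$.
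At this time, Proposition \ref{prop:signal} yields
\[
E(t)=-\int\chi\eta\,pu_x\,dx+o(1)\le C\delta^{\frac12}+o(1).
\]
Hence $E(T)\le C\delta^{\frac12}+o(1)$, which proves \eqref{tight} and \eqref{L2}.

By \eqref{H2} and \eqref{L2}, $\sup_x\|u(t)\|_{L^2(x,x+1)}\to0$.
Together with $u_x\le A$, this implies $\|u(t)\|_{L^\infty}\to0$.
The proof of Theorem \ref{thm} is complete.

Finally, we justify the remark that $W\ne0$ if $\int xu_0\,dx\ne0$.
To the left of $\gamma_0$, \eqref{energy} is an equality.
By the identity in \eqref{flux},
\[
\lim_{t\to\infty}\|u(t)\|_{L^2}^2\ge\frac23\int_0^\infty U_t(t,0)^2dt .
\]
The right hand side is positive, because $U_{tt}(0,0)=\int xu_0\,dx$ by \eqref{pt}.

\appendix

\section{Remark on the conjecture of Grimshaw, Helfrich, and Johnson} \label{appendix}

It was conjectured in \cite{GHJ12} that a change of sign of $1-3u_0''$ always leads to wave breaking.
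In \cite[Theorem 2]{GP14}, this was proved under additional assumptions on the data and on the solution.
They can be removed by a test function argument.
For the related Degasperis--Procesi equation, a sharp criterion was recently obtained by Luo et al. \cite{LYY26}.

\begin{prop}
Let $u_0\in H^3(\R)$ satisfy $3u_0''>1$ at some point.
Then \eqref{OH} has no solution in $C([0,\infty);H^3(\R))$.
\end{prop}

\begin{proof}
Suppose that $u$ is such a solution.
Let $X(t,y)$ be its flow and $\psi:=\log X_y$.
As computed in \cite[Section 3]{GP14},
\[
3\psi_{ty}=e^\psi+(3u_0''(y)-1)e^{-2\psi}.
\]
Hence $\psi_{ty}\ge c(1+\psi^2)$ on $[0,\infty)\times I$, for some bounded open interval $I$ and some $c>0$.
Fix a nontrivial $\eta\in C_0^\infty((0,1)\times I)$, and let $\eta_T(t,y):=\eta(t/T,y)$.
Testing with $\eta_T^4$ and using $|\partial_t\partial_y\eta_T^4|\le CT^{-1}\eta_T^2$, we obtain
\[
c\iint\eta_T^4(1+\psi^2)\,dydt\le\frac CT\iint\eta_T^2|\psi|\,dydt\le c\iint\eta_T^4\psi^2dydt+\frac{C'}T .
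\]
Thus $T\lesssim T^{-1}$, which is false for large $T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS15} A. Boutet de Monvel and D. Shepelsky, \emph{The Ostrovsky--Vakhnenko equation by a Riemann--Hilbert approach}, J. Phys. A \textbf{48} (2015), 035204.

\bibitem{Boy05} J. P. Boyd, \emph{Microbreaking and polycnoidal waves in the Ostrovsky--Hunter equation}, Phys. Lett. A \textbf{338} (2005), 36--43.

\bibitem{CdR15} G. M. Coclite and L. di Ruvo, \emph{Oleinik type estimates for the Ostrovsky--Hunter equation}, J. Math. Anal. Appl. \textbf{423} (2015), 162--190.

\bibitem{Daf77} C. M. Dafermos, \emph{Generalized characteristics and the structure of solutions of hyperbolic conservation laws}, Indiana Univ. Math. J. \textbf{26} (1977), 1097--1119.

\bibitem{DZ93} P. Deift and X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. \textbf{137} (1993), 295--368.

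\bibitem{GHJ12} R. Grimshaw, K. Helfrich, and E. R. Johnson, \emph{The reduced Ostrovsky equation: integrability and breaking}, Stud. Appl. Math. \textbf{129} (2012), 414--436.

\bibitem{GP14} R. Grimshaw and D. Pelinovsky, \emph{Global existence of small-norm solutions in the reduced Ostrovsky equation}, Discrete Contin. Dyn. Syst. \textbf{34} (2014), 557--566.

\bibitem{HN15} N. Hayashi and P. I. Naumkin, \emph{Large time asymptotics for the reduced Ostrovsky equation}, Comm. Math. Phys. \textbf{335} (2015), 713--738.

\bibitem{HNN13} N. Hayashi, P. I. Naumkin, and T. Niizato, \emph{Asymptotics of solutions to the generalized Ostrovsky equation}, J. Differential Equations \textbf{255} (2013), 2505--2520.

\bibitem{HWZ24} L. Huang, D.-S. Wang, and X. Zhu, \emph{Long-time asymptotics of the Tzitz\'eica equation on the line}, arXiv:2404.04999.

\bibitem{Hun90} J. K. Hunter, \emph{Numerical solutions of some nonlinear dispersive wave equations}, Lectures in Appl. Math. \textbf{26} (1990), 301--316.

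\bibitem{Its81} A. R. Its, \emph{Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations}, Soviet Math. Dokl. \textbf{24} (1981), 452--456.

\bibitem{KLM14} R. A. Kraenkel, H. Leblond, and M. A. Manna, \emph{An integrable evolution equation for surface waves in deep water}, J. Phys. A \textbf{47} (2014), 025208.

\bibitem{Kru70} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Mat. Sb. \textbf{81} (1970), 228--255.

\bibitem{Lax57} P. D. Lax, \emph{Hyperbolic systems of conservation laws II}, Comm. Pure Appl. Math. \textbf{10} (1957), 537--566.

\bibitem{LPS10} Y. Liu, D. Pelinovsky, and A. Sakovich, \emph{Wave breaking in the Ostrovsky--Hunter equation}, SIAM J. Math. Anal. \textbf{42} (2010), 1967--1985.

\bibitem{LS05} H. Lundmark and J. Szmigielski, \emph{Degasperis--Procesi peakons and the discrete cubic string}, Int. Math. Res. Pap. (2005), 53--116.

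\bibitem{LYY26} Z. Luo, W. Ye, and Z. Yin, \emph{A sharp criterion for finite-time blow-up and global existence in the Degasperis--Procesi equation}, arXiv:2611.39877.

\bibitem{MF23} R. Ma and E. Fan, \emph{Soliton resolution and asymptotic stability of $N$-loop-soliton solutions for the Ostrovsky--Vakhnenko equation}, arXiv:2310.13657.

\bibitem{Nii14} T. Niizato, \emph{Asymptotic behavior of solutions to the short pulse equation with critical nonlinearity}, Nonlinear Anal. \textbf{111} (2014), 15--32.

\bibitem{Oka17} M. Okamoto, \emph{Large time asymptotics of solutions to the short-pulse equation}, NoDEA Nonlinear Differential Equations Appl. \textbf{24} (2017); arXiv:1612.07869.

\bibitem{SSK10} A. Stefanov, Y. Shen, and P. G. Kevrekidis, \emph{Well-posedness and small data scattering for the generalized Ostrovsky equation}, J. Differential Equations \textbf{249} (2010), 2600--2617.

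\bibitem{VP02} V. O. Vakhnenko and E. J. Parkes, \emph{The calculation of multi-soliton solutions of the Vakhnenko equation by the inverse scattering method}, Chaos Solitons Fractals \textbf{13} (2002), 1819--1826.

\end{thebibliography}

\end{document}
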